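\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\ee}{{\bf e}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\VV}{{\mathbb{V}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\op}{\operatorname}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Sing}{\op{Sing}}
\newcommand{\codim}{\op{codim}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
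\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Transversality for singularities of theta divisors]{A transversality theorem for singularities of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that singularities of theta divisors impose independent conditions on the moduli space $\calA_g$ of principally polarized abelian varieties, away from non-simple abelian varieties and a locus whose codimension is about one third of $\dim\calA_g$. More precisely, if independence fails on a smoothable subscheme of length $\ell$ along a subvariety of $\calA_g$ containing a simple abelian variety, then this subvariety has codimension at least $g^2/6-4\ell g$.

It follows that every locus defined by isolated singularities of total Milnor number at most $g/25$ has the expected codimension. It also follows that for simple abelian varieties, outside codimension $g^2/6-8g$, the only points of multiplicity at least three are odd two-torsion points, and the gradient loci generalizing the locus of intermediate Jacobians of cubic threefolds are smooth.
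\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Many of the geometrically defined subvarieties of the moduli space $\calA_g$ of principally polarized abelian varieties (ppav) are obtained by prescribing singularities of the theta divisor. Jacobians appear in this way in the work of Andreotti and Mayer \cite{am}, and intermediate Jacobians of cubic threefolds are distinguished by a triple point. Such a locus comes with an expected codimension, and computations of its class by Chern class methods require this to be the actual one. For example, the formula of Grushevsky and Hulek \cite{gh} for the class of the locus $I^{(g)}$ of ppav with a singular odd two-torsion point is conditional on such a statement, conjectured in \cite{gsm2}.

For hypersurfaces in a sufficiently ample linear system, statements of this kind follow from Bertini's theorem. A theta divisor does not move in a linear system, and the only way to perturb it is to deform the abelian variety. Whether this is enough to deform its singularities independently is the analogue for $\calA_g$ of the Petri problem for curves.

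The published results concern mainly small codimension. Mumford \cite{mu2} computed the class of the divisor of singular theta divisors, and Debarre \cite{de} found its components. Degenerate double points were studied by Grushevsky and Salvati Manni \cite{gsm1} and by Smith and Varley \cite{sv2}, and Farkas, Grushevsky, Salvati Manni and Verra \cite{fgsv} treated the codimension two locus that they define. Ciliberto and van der Geer \cite{cg} bounded the codimension of the loci of non-isolated singularities. In a different direction, Meng and Popa \cite{mp} bound the dimension of the multiplicity loci of an individual theta divisor. Much of the work on moduli proceeds by degenerating to semi-abelian varieties of small torus rank, see also \cite{gh2}.

In this paper we prove a transversality theorem for singularities of any analytic type, at torsion and non-torsion points alike, which is valid in a range of codimensions proportional to $\dim\calA_g$. The proof uses one degeneration, of torus rank about $g/3$. We reach it by means of the Ax--Schanuel theorem, which also lets us control the limits of the singular points. All varieties are defined over $\CC$.

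\section{Statement of results and further outlook}\label{sec:results}

Let $(A,\Theta)$ be a ppav with $\Theta$ symmetric, and let $\theta$ be the section of $\calL=\calO(\Theta)$ defining $\Theta$. We give $\Sing\Theta$ the scheme structure defined by $\theta$ and its first derivatives. We let $-1$ act on $\calL$ so that $\theta$ is invariant, and denote invariants by a superscript $+$. For a finite symmetric subscheme $\zeta\subset\Sing\Theta$, second derivatives define a map
$$
 \mu_\zeta:\Sym^2T_0A\longrightarrow H^0(\zeta,\calL)^+,\qquad v\cdot v'\longmapsto\partial_v\partial_{v'}\theta|_\zeta .
$$
By the heat equation this is the Kodaira--Spencer map from the tangent space of $\calA_g$ to the symmetric deformations of the singularities along $\zeta$; see \cite{sv1}.

We call a finite subscheme of $A$ {\em obstructed} if it contains a symmetric subscheme $\zeta\subset\Sing\Theta$ for which $\mu_\zeta$ is not surjective. A finite subscheme is {\em smoothable} if it is a limit of reduced ones. Put
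$$
 \calB_g(\ell):=\{(A,\Theta)\mid A\text{ has an obstructed smoothable subscheme of length }\ell\}.
$$
This is a closed subset of $\calA_g$, and it increases with $\ell$. Our main result is the following.

\begin{thm}\label{thm:main}
Every irreducible component of $\calB_g(\ell)$ either consists of non-simple abelian varieties, or has codimension at least
$$
 \frac{g^2}{6}-4\ell g
$$
in $\calA_g$.
\end{thm}

We first apply this to isolated singularities. By a {\em stratum} we mean the locus of ppav whose theta divisor has exactly a given finite list of isolated singularities, up to analytic isomorphism compatible with $-1$. Its expected codimension is $\dim H^0(\Sing\Theta,\calL)^+$. Its Milnor number is the sum of the Milnor numbers of all the singular points.

\begin{cor}\label{cor:strata}
Every irreducible component of a stratum of Milnor number at most $g/25$ has the expected codimension. At its general point $\calA_g$ induces a simultaneous versal symmetric deformation of the singularities. In particular, for $k\le g/50$ every component of the locus of theta divisors with exactly $k$ pairs of nodes has codimension $k$, and at its general point the pairs can be smoothed independently.
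\end{cor}

The loci studied in \cite{gh} have codimension $g$, and so lie well inside the range of the theorem. For an odd characteristic $m$ let $G_m\subset\calA_g(2)$ be the zero scheme of $\op{grad}_z\theta_m(\tau,0)$, so that $I^{(g)}$ is the image of $G_m$.

\begin{cor}\label{cor:triple}
{\rm (i)} There is a closed subset of $\calA_g$ of codimension at least $g^2/6-8g$ outside which every simple ppav has the following properties. Each point of $\Theta$ of multiplicity at least three is an odd two-torsion point $m$. Its tangent cone is a cubic depending on all $g$ variables, and $G_m$ is smooth of codimension $g$ at this ppav.

{\rm (ii)} Let $9k+5n<g/6$. Any $k$ of the loci $G_m$ and any $n$ of the theta-null divisors meet transversally, in codimension $kg+n$, at the general point of each component of their intersection that contains a simple ppav.

{\rm (iii)} Let $g>102$. At the general point of each component of $G_m$ containing a simple ppav, the triple point at $m$ is ordinary, as it is for the intermediate Jacobian of a cubic threefold.
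\end{cor}

\begin{rem}
Non-simple abelian varieties have to be excluded. For a general product $E\times B$ with $g\ge4$, two non-opposite points of $\Theta_B$ with the same Gauss image give singular points of $\Theta$ with proportional Hessians. Thus $\calA_1\times\calA_{g-1}\subset\calB_g(4)$. The theorem therefore shows that $\calB_g(\ell)$ has codimension exactly $g-1$ for $4\le\ell\le(g-6)/24$.
\end{rem}

Several questions remain. We do not describe the non-simple components of $\calB_g(\ell)$, and we do not decide which strata are non-empty. We also see no reason for the constant $1/6$ to be optimal. Since a general Jacobian of large genus has triple points away from the two-torsion, the best possible statement for fixed $\ell$ would be that components containing a simple ppav have dimension $O(g)$.

\smallskip
The proof is organized as follows. Sections \ref{sec:periods}--\ref{sec:translates} contain three tools. In section \ref{sec:model} we describe a degeneration of torus rank $s$ in which an obstruction splits into about $s$ separate conditions on the extension data. In section \ref{sec:boundary} we show that any large family of obstructed schemes has a limit of this kind, with Hodge generic abelian part. Section \ref{sec:proofs} concludes by counting dimensions.

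The idea of reaching the boundary by intersecting with a Hecke translate of a locus of products is due to Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst}, who build on work of Khelifa and Urbanik. The use of Ax--Schanuel to control sections of abelian schemes goes back to \cite{acz} and \cite{gao}.

\section{Differentials with constant periods}\label{sec:periods}

A ppav is {\em Hodge generic} if its Mumford--Tate group is $\op{GSp}_{2g}$, and an irreducible subvariety of $\calA_g$ is Hodge generic if it contains such a point. Hodge generic ppav are simple. We denote the Hodge bundle by $\EE$ and its Chern classes by $\lambda_i$, and we write $\ee(x)=\exp(2\pi ix)$.

Let $S$ be a smooth irreducible variety of positive dimension, and let $A\to S$ be a family of ppav whose classifying map is quasi-finite with Hodge generic image. Let $y_1,\dots,y_\rho$ be sections that are linearly independent over $\ZZ$, and disjoint from each other and from $0$. We allow $\rho=0$. Consider the variation of mixed Hodge structure
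$$
 \VV=H^1(A,\{0,y_1,\dots,y_\rho\}),\qquad F^1\VV=\EE .
$$
By Andr\'e's description of the Mumford--Tate group of a $1$-motive \cite{an}, the derived Mumford--Tate group at a very general point $p\in S$ is
$$
 \mathbf G=\Sp_{2g}\ltimes(\CC^{2g})^\rho .
$$
By his normality theorem, the connected algebraic monodromy group of any irreducible subvariety through $p$ is normal in $\mathbf G$. If the subvariety has positive dimension, this group surjects onto $\Sp_{2g}$, and hence equals $\mathbf G$.

We use the following form of the Ax--Schanuel theorem, from \cite[Theorem 1.1]{bt}; see also \cite[Theorem A]{bcfn}. Let $P\to S$ be the algebraic principal $\mathbf G$-bundle of frames of $\VV\otimes\calO_S$, with its flat connection. {\em If $V\subset P$ is an algebraic subvariety, and $R$ is a component of its intersection with a horizontal leaf such that $\dim R>\dim V-\dim\mathbf G$, then the image of $R$ lies in a subvariety of $S$ whose algebraic monodromy group is smaller than $\mathbf G$.}

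Let $\calK\subset\EE$ be an algebraic subbundle of corank $k$, and for $n\le g-k$ let $\calK^{[n]}$ be the bundle of linearly independent $n$-tuples in $\calK$. Let $\Omega_n$ be the variety of $n$-tuples in a fiber of $\VV_\CC$ whose images in $H^1(A,\CC)$ are independent and span an isotropic subspace. It is a single $\mathbf G$-orbit, of dimension $n(2g+\rho)-\binom n2$. Locally on $S$, taking absolute and relative periods gives a holomorphic map
$$
 \Pi:\calK^{[n]}\longrightarrow\Omega_n .
$$

\begin{prop}\label{prop:periods}
Suppose that $e:=n(g+\rho+k)-\binom n2\le\dim S$. Then at every point lying over a very general point of $S$, the fiber of $\Pi$ has dimension $\dim S-e$. In particular $\Pi$ is a submersion on a non-empty open set.
\end{prop}

\begin{proof}
We have $\dim\calK^{[n]}-\dim\Omega_n=\dim S-e$. Fix $\phi\in\Omega_n$. The frames carrying $\phi$ into $\calK^{[n]}$ form an algebraic subvariety $V\subset P$ of codimension $e$, and $\Pi^{-1}(\phi)$ is its intersection with a horizontal leaf. A component of dimension greater than $\dim S-e\ge0$ would thus lie over a positive-dimensional subvariety with smaller monodromy group. No such subvariety passes through a very general point.
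\end{proof}

Recall that cotangent vectors to the Siegel space $\calH_h$ are quadrics on $\CC^h$.

\begin{lm}\label{lm:conormal}
Let $Z\subset\calA_h$ be irreducible and Hodge generic. Suppose that on some analytic open subset of its smooth locus there is a non-zero holomorphic conormal field consisting of quadrics of corank at least $\kappa$. Then $\codim Z>\binom{\kappa+1}2$.
\end{lm}

\begin{proof}
On a smaller open set $Z_0\subset\calH_h$ the field has constant rank $n\le h-\kappa$. We can write it as $MM^t$, with $M(\tau)$ a holomorphic $h\times n$ matrix of rank $n$. Thus $\op{tr}(M^td\tau\,M)=0$ on $Z_0$. Let $C$ be the group of orthogonal similitudes of $\CC^n$, of dimension $\binom n2+1$, and define
$$
 f:Z_0\times C\to\CC^{2hn},\qquad(\tau,c)\mapsto(X,Y)=(Mc,\tau Mc).
$$
The pullback of $\op{tr}(X^tdY-Y^tdX)$ is a multiple of $\op{tr}(M^td\tau\,M)$, so it vanishes. Hence the image of $df$ is isotropic for the standard symplectic form, and has dimension at most $hn$. With $e=hn-\binom n2$, all fibers of $f$ therefore have dimension at least $\dim Z-e+1$.

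Now $(X,Y)$ are the periods of the $n$ differentials $X^tdz$, so the fibers of $f$ embed in fibers of $\Pi$, for $\calK=\EE$ and $\rho=0$. By proposition \ref{prop:periods} we must have $\dim Z<e$. It remains to note that $\binom{h+1}2-e=\binom{h-n+1}2$.
\end{proof}

For a ppav $B$ of dimension $h$, consider all non-zero linear combinations of at most $\ell$ theta functions with rational characteristics. Let $\kappa_\ell(B)\ge0$ be the least non-negative integer bounding the dimensions of the singular loci of their divisors. The next lemma uses the conormal argument of \cite{am} and \cite{cg}.

\begin{lm}\label{lm:kappa}
Let $B$ be a very general point of an irreducible Hodge generic subvariety $Z\subset\calA_h$, and put $\kappa=\kappa_\ell(B)$. Then $\codim Z\ge\binom{\kappa+1}2-\ell$.
\end{lm}

\begin{proof}
We may assume $\kappa>0$. There are countably many choices of $\ell$ distinct characteristics. Hence for one choice, after passing to a level cover, there is an irreducible subvariety of $Z\times\PP^{\ell-1}$ surjecting onto $Z$ along which the corresponding combination $\varphi$ is singular in dimension at least $\kappa$. Take a component of its fiber over $\PP^{\ell-1}$ through a Hodge generic point. This gives a Hodge generic $Z_1\subset Z$, of codimension less than $\ell$ in $Z$, on which the coefficients of $\varphi$ are constant. So $\varphi$ satisfies the heat equation.

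Choose a smooth piece $Y$ of the family of singular loci, submersive over an open subset of $Z_1$ with fibers of dimension at least $\kappa$, along which $\varphi$ has constant multiplicity $m\ge2$ in $z$. Let $\psi$ be a $z$-derivative of $\varphi$ of order $m-2$ whose Hessian is non-zero at a point of $Y$. Both $\psi$ and $\op{grad}_z\psi$ vanish on $Y$. It follows that $d_\tau\psi$ is conormal to $Z_1$, and that the Hessian of $\psi$ kills the tangent spaces to the fibers of $Y$. By the heat equation $d_\tau\psi$ is a non-zero multiple of this Hessian, so lemma \ref{lm:conormal} applies to $Z_1$.
\end{proof}

\section{Specialization of Hodge generic subvarieties}\label{sec:special}

We will need to know that a limit of large Hodge generic subvarieties has a Hodge generic component. We detect this with the class $\lambda_h\lambda_{h-1}$, whose vanishing on the boundary of the moduli space of curves is familiar from Faber's work \cite{fa}.

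A point of $\calH_h$ is a Lagrangian subspace $L\subset H=\CC^{2h}$, and a tangent vector is a symmetric map $X:L\to H/L$. We call a space of tangent vectors {\em wide} if, for some $\omega_1,\omega_2\in L$, the map $X\mapsto(X\omega_1,X\omega_2)$ has rank $2h-1$ on it. By symmetry this is the largest possible rank. For a cycle $Y$ of dimension $d\ge2h-1$ on a smooth projective toroidal compactification of a level cover of $\calA_h$, put
$$
 \nu(Y)=\lambda_h\lambda_{h-1}\lambda_1^{d-2h+1}\cdot Y .
$$

\begin{prop}\label{prop:nu}
Let $Y$ be irreducible. Then $\nu(Y)\ge0$, and $\nu(Y)>0$ if and only if $Y$ has a wide tangent space at some smooth interior point. In this case $Y$ is Hodge generic.
\end{prop}

\begin{proof}
The class $\lambda_h$ vanishes on the boundary \cite{vdg}, so we may assume that $Y$ meets the interior. Then $\nu(Y)$ is the integral of the corresponding Chern form of the Hodge metric \cite{mu1,ko}.

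At a base point, the Chern forms of $\EE$ agree with those of the dual tautological bundle on the Lagrangian Grassmannian. There $c_hc_{h-1}$ is the class of the Schubert variety of Lagrangians containing a given isotropic plane. Its invariant representative is the average of this Schubert variety under the compact symplectic group. At $L$ it is therefore the average, over orthonormal pairs $\omega_1,\omega_2\in L$, of the pullbacks of the volume form of $\CC^{2h-1}$ under $X\mapsto(X\omega_1,X\omega_2)$, up to a positive constant. Since $\lambda_1$ is a K\"ahler form, the first two assertions follow.

Now suppose that $Y$ has a wide tangent space at $L$. Let $\mathbf H$ be the connected algebraic monodromy group of $Y$. Its Lie algebra $\mathfrak h\subset\mathfrak{sp}(H)=\Sym^2H$ is semisimple, is a Hodge substructure, and contains the tangent space of $Y$. Write $\langle\,,\rangle$ for the symplectic form, and normalize the trace form by $(v^2,w^2)=\langle v,w\rangle^2$. Let $P$ be the orthogonal projector onto $\mathfrak h$.

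The polynomial $f(v,w)=(Pv^2,w^2)$ is $\mathbf H$-invariant. It vanishes on $L\times L$, because $P$ preserves the isotropic subspace $\Sym^2L$. By wideness $\mathbf H\cdot(L\times L)$ has dimension $4h-1$, so it is dense in the quadric $\langle v,w\rangle=0$. Hence $f(v,w)=\langle v,w\rangle\langle Tv,w\rangle$ for some linear map $T$, that is, $Pv^2=v\cdot Tv$.

If $t_i$ are the eigenvalues of $T$, then those of $P$ are $(t_i+t_j)/2$ for $i\le j$. These must all be $0$ or $1$, which forces the $t_i$ to be equal. As $P\ne0$, we get $P=1$ and $\mathbf H=\Sp(H)$.
\end{proof}

\section{Translates of a finite scheme}\label{sec:translates}

Let $(B,\Theta_B)$ be a ppav of dimension $h$ with period matrix $\tau$, and let $\theta$ be its theta function, a section of $\calL_B$. We use the Chern connection
$$
 \nabla_v=\partial_v+f_v(z),\qquad f_v(z)=2\pi i\,v^t(\op{Im}\tau)^{-1}\op{Im}z\qquad(v\in\CC^h).
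$$
Note that $f_v$ is additive in $z$. A smooth section is restricted to a finite subscheme by taking the holomorphic part of its Taylor series. For a finite subscheme $\zeta\subset B$ put $\calW_b=H^0(\zeta+b,\calL_B)$ and
$$
 \Sigma(\zeta)=\{b\in B\mid\theta\text{ and the }\nabla_v\theta\text{ do not span }\calW_b\}.
$$

\begin{lm}\label{lm:translates}
If $B$ is simple and $\zeta$ has length $n\le\ell$, then $\dim\Sigma(\zeta)\le\kappa_\ell(B)+n-1$.
\end{lm}

\begin{proof}
Consider the pairs $(b,[\eta])$, with $\eta\in\calW_b^\vee$ killing $\theta$ and all $\nabla_v\theta$. Modulo $\theta$, the section $\nabla_v\theta$ depends holomorphically on $b$, so these pairs form a projective variety. We bound the dimension of each component $I$ by induction on $n$.

Each subscheme of $\zeta$ of length $n-1$ defines a hyperplane subbundle of $\PP(\calW^\vee)$. If $I$ meets one of these, the bound follows by induction. So assume that it meets none, and that $\dim I>0$. Then $I\to B$ is finite, as its fibers are complete and affine. Moreover every $\eta$ in $I$ generates $\calW_b^\vee$ freely as an $\calO_\zeta$-module, because it is not annihilated by any minimal ideal.

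Let $\tilde I$ be a resolution of $I$. By the above, the line bundle on $\zeta\times\tilde I$ with fibers $(\calL_B)_{z+b}$ is a pullback from $\tilde I$. Thus $\zeta$ lies in one scheme-theoretic fiber of the homomorphism
$$
 B\cong\op{Pic}^0(B)\longrightarrow\op{Pic}^0(\tilde I).
$$
This homomorphism is non-zero and $B$ is simple, so its kernel is finite and reduced. After a translation, $\zeta$ therefore consists of $n$ distinct torsion points $z_i$.

Trivialize $(\calL_B)_{b+z_i}$ over $\CC^h$ so that $\theta$ becomes the theta function $\theta[z_i](b)$ with rational characteristic $z_i$. In these trivializations $\nabla_v$ is the same operator for all $i$, and the factors of automorphy agree up to roots of unity. Write $\eta=(c_1,\dots,c_n)$, where all $c_i\ne0$. A power of $c_i/c_1$ is a holomorphic function on $\tilde I$, so $c_i/c_1$ is constant. The image of $I$ thus lies in the singular locus of the divisor of $\sum c_i\theta[z_i]$, and $\dim I\le\kappa_\ell(B)$.
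\end{proof}

\section{A degeneration of the theta function}\label{sec:model}

Write $g=s+h$. Let $\Theta$ have even characteristic, and let $q$ be the quadratic form on $H_1(A,\ZZ/2)=A[2]$ given by the parity of the multiplicity of $\Theta$. Let $U\subset H_1(A,\ZZ)$ be a primitive isotropic sublattice of rank $s$ with $q|_U\ne0$.

We choose a symplectic basis in which $U$ is spanned by the first $s$ real periods. By Witt's theorem we can do this so that the characteristic of $\Theta$ vanishes except for a non-zero vector $\varepsilon$ in its first $s$ upper entries. The lattice $\ZZ^s+\ZZ\,\varepsilon/2$ has a basis contained in $\ZZ^s+\varepsilon/2$. We change the first $s$ coordinates accordingly, and write
$$
 \tau=\begin{pmatrix}\sigma&b^t\\ b&\tau'\end{pmatrix},\qquad (w,z)\in\CC^s\times\CC^h .
$$
The equation of $\Theta$ becomes
$$
 \sum_{n\in\ZZ^s,\ n_1+\dots+n_s\ {\rm odd}}\ee\left(\tfrac12n^t\sigma n+n^tw\right)\theta(\tau',z+bn).
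$$
Put $\sigma=t\cdot1_s+\sigma_0$ and let $\op{Im}t\to\infty$. After division by $\ee(t/2)$ only the terms $n=\pm e_j$ survive, and the series converges locally uniformly to
\begin{equation}\label{F}
 F=\sum_{j=1}^sa_j\left(x_j\theta(z+b_j)+x_j^{-1}\theta(z-b_j)\right),\qquad x_j=\ee(w_j).
\end{equation}
Here $a_j\ne0$, the $b_j$ are the columns of $b$, and $\theta$ is the theta function of the ppav $B$ with period matrix $\tau'$. The function $F$ is an even section of a line bundle $\calL$ on a semi-abelian variety $\pi:G\to B$ of torus rank $s$. We define obstructed subschemes of $G$ as in section \ref{sec:results}, using $F$. A limit of obstructed subschemes is obstructed.

Take a smooth toroidal compactification of a level cover of $\calA_g$ whose fan contains the ray through $1_s$, and let $\calG$ be the semi-abelian scheme over it \cite{fc}. The limits above are the points of the open stratum $D$ of the corresponding boundary divisor. The map from $D$ to the data $(B,b)$ has fibers of dimension $\binom{s+1}2-1$.

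Multiplication by $x_j$ identifies $\pi^*t_{b_j}^*\calL_B$ with $\calL$. We call a subscheme $\zeta\subset G$ of length $\ell$ {\em spread} if, for every set $J$ of $\ell$ indices, the map
$$
 \bigoplus_{j\in J}H^0(\pi(\zeta)+b_j,\calL_B)\longrightarrow H^0(\zeta,\calL),\qquad(f_j)\mapsto\sum x_j\pi^*f_j
$$
is surjective. Here $\pi(\zeta)$ is the scheme-theoretic image. Being spread is an open condition in families, since the $f_j$ extend to local sections on $B$.

\begin{prop}\label{prop:model}
If $\zeta\subset G$ is obstructed and spread, then $b_j\in\Sigma(\pi(\zeta))$ for all but at most $\ell-1$ indices $j$.
\end{prop}

\begin{proof}
There are a symmetric subscheme $\zeta'\subset\zeta$ on which $F$ and its first derivatives vanish, and a non-zero invariant functional $\xi$ on $H^0(\zeta',\calL)$ killing all second derivatives of $F$. Define $\eta_j(f)=\xi(x_j\pi^*f)$. As $\zeta$ is spread, at most $\ell-1$ of the $\eta_j$ vanish. It suffices to show that $\eta_j$ kills $\theta$ and $\nabla_v\theta$.

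Let $\delta_j=x_j\partial/\partial x_j$. By (\ref{F}),
$$
 \delta_j^2F=a_j\left(x_j\theta(z+b_j)+x_j^{-1}\theta(z-b_j)\right).
$$
The two terms are exchanged by $-1$, so $\eta_j(\theta)=0$. Next, by the additivity of $f_v$,
\begin{multline*}
 \partial_v\delta_jF+f_v(z)\,\delta_jF+f_v(b_j)\,\delta_j^2F\\
 =a_j\left(x_j(\nabla_v\theta)(z+b_j)-x_j^{-1}(\nabla_v\theta)(z-b_j)\right).
\end{multline*}
The left side is killed by $\xi$, since $\delta_jF$ vanishes on $\zeta'$. As $\nabla_v\theta$ is odd, the two terms on the right, taken with their signs, are again exchanged by $-1$. Hence $\eta_j(\nabla_v\theta)=0$.
\end{proof}

\section{Reaching the boundary}\label{sec:boundary}

Let $S$ be smooth and irreducible, with an unramified map to $\calA_g(N)$ whose image is Hodge generic. Let $\zeta$ be a flat family of subschemes of length $\ell$ of the corresponding ppav, supported on disjoint sections $z_1,\dots,z_r$. We write the group generated by these sections as
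$$
 \ZZ y_1\oplus\dots\oplus\ZZ y_\rho\oplus\Gamma,\qquad \Gamma\text{ finite}.
$$
We assume that $8$ and the order of $\Gamma$ divide $N$, and we fix a symmetric theta divisor with even characteristic. We may shrink $S$ freely.

\begin{prop}\label{prop:boundary}
Suppose that $\ell\le s<g-\ell-2$ and
$$
 \dim S\ge(s+2)(g+\ell)-\binom{s+2}2 .
$$
Then for a suitable $U$ of rank $s$, the closure of $S$ in the relative Hilbert scheme of $\calG$ contains a point over $D$ at which $B$ is Hodge generic and $\zeta$ is spread.
\end{prop}

\begin{proof}
{\em Step 1: the choice of $U$.} Let $\calK\subset\EE$ consist of the differentials whose local primitives are constant on each connected component of the scheme $\zeta$. After shrinking $S$ this is an algebraic subbundle, of corank $k\le\ell-r$. Since $\rho+k\le\ell$, proposition \ref{prop:periods} shows that $\Pi:\calK^{[s+2]}\to\Omega_{s+2}$ is a submersion on an open set of points $(p,\omega_1,\dots,\omega_{s+2})$.

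The classes $\omega_1,\dots,\omega_s$ and their conjugates span the complexification of a real symplectic subspace $H_s$ of dimension $2s$. We view it in $H_1(A,\RR)$ by means of the polarization. These subspaces fill an open subset of the real Grassmannian. We claim that $H_s$ can be chosen rational, and containing a primitive isotropic lattice $U$ of rank $s$ such that
\begin{equation}\label{U}
 q|_U\ne0,\qquad \Gamma\perp U,\qquad\Gamma\cap(U\otimes\QQ/\ZZ)=0 .
\end{equation}

Indeed, $\Gamma$ has at most $\ell$ generators, so it comes from a unimodular symplectic sublattice of rank $2\ell$. In the orthogonal complement choose $U_0$ with $q|_{U_0}\ne0$. It satisfies (\ref{U}), and these conditions depend only on $U_0$ modulo $N$. Choose a rational symplectic subspace $H_0\supset U_0$ of dimension $2s$. By weak approximation, the $\gamma\in\Sp_{2g}(\QQ)$ that are integral at the primes dividing $N$ and congruent to $1$ modulo $N$ are dense in $\Sp_{2g}(\RR)$. For a suitable such $\gamma$ we can take $H_s=\gamma H_0$ and $U=\gamma(U_0\otimes\QQ)\cap H_1(A,\ZZ)$.

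\smallskip
{\em Step 2: a family of non-simple fibers.} In the coordinates of section \ref{sec:model}, the locus where $H_s$ is a Hodge substructure has the equation $b=\tau'u+v$, with $u,v$ constant rational matrices. Put
$$
 \sigma'=\sigma-u^t\tau'u,\qquad w'=w-u^tz .
$$
Then $(\sigma',\tau')$ identifies this locus with $\calH_s\times\calH_h$. The equation $w'=0$ defines an abelian subvariety $B'\subset A$ isogenous to $B$. The quotient $A/B'$ has coordinates $w'$, and its lattice depends only on $\sigma'$. The $\omega_j$ with $j\le s$ span the same space as the $dw'_j$.

For sufficiently divisible $M$ we obtain a morphism $\calA_s(M)\times\calA_h(M)\to\calA_g(N)$, and the quotients $A/B'$ form an abelian scheme $\calX\to\calA_s(M)$. In the fiber product with $S$, take the closed subset where all $dw_j'$ lie in $\calK$, and let $T$ be its component through $p$. The images of the $y_i$, and the ppav $B$, define morphisms
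$$
 \alpha:T\to\calX^\rho,\qquad\beta:T\to\calA_h(M),
$$
where $\calX^\rho$ is the fiber power over $\calA_s(M)$.

The absolute and relative periods of the $dw'_j$ amount to $\sigma'$ and the $w'(y_i)$, which are local coordinates on $\calX^\rho$. Since $\Pi$ is a submersion, $T$ is smooth and $\alpha$ is submersive at $p$. The map $\beta$ is an immersion on the fibers of $\alpha$.

We claim that the tangent space at $p$ to the fiber of $\alpha$ is wide. Keep the periods of $\omega_1,\dots,\omega_s$ fixed. The components of $\omega_{s+1},\omega_{s+2}$ in $H^1(B,\CC)$ are independent. Every first order deformation of them as an isotropic pair extends to a tangent vector of $\Omega_{s+2}$, which lies in the image of $d\Pi$. Modulo $H^{1,0}(B)$ these deformations form a space of dimension $2h-1$, and this is the claim.

\smallskip
{\em Step 3: the limit.} Extend $\calX$ to a semi-abelian scheme over a toroidal partial compactification of $\calA_s(M)$ along the ray through $1_s$. The boundary fibers are tori. Choose a point $x_\infty$ of the $\rho$-th power of one of them, with coordinates $w'_j(y_i)=c_{ji}$ such that the numbers $\ee(c_{ji})$ are algebraically independent over $\QQ$.

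Let $\overline T$ be the closure of $(\alpha,\beta)(T)$ in the product of the extended $\calX^\rho$ with a smooth projective toroidal compactification of $\calA_h(M)$. Wideness is an open condition, so by proposition \ref{prop:nu} the general fiber of $\overline T$ over $\calX^\rho$ has $\nu>0$. Specialize this fiber along a general curve through $x_\infty$. The limit cycle has the same $\nu$, so by proposition \ref{prop:nu} it has a Hodge generic component. Choose a Hodge generic point $B$ on it. Then $(x_\infty,B)\in\overline T$.

We thus have a sequence in $T$ along which $\tau'$, $b$ and $\sigma-t\cdot1_s$ converge, for suitable $t$ with $\op{Im}t\to\infty$. The points $y_i$ have lifts with $w'_j(y_i)\to c_{ji}$. Translating by periods of $B'$ and passing to a subsequence, we may assume that these lifts converge in $\CC^g$.

By (\ref{U}) the points of $\Gamma$ also converge in $G$. Their limits have rational $w'$-coordinates, and have distinct images in $B$. So all the $z_i$ converge in $G$, and after passing to a further subsequence so does $\zeta$.

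\smallskip
{\em Step 4: the limit is spread.} Write $z_i=\sum_mn_{im}y_m+\gamma_i$ with $\gamma_i\in\Gamma$. The periods of $G$ have rational $w'$-coordinates. Hence for any lift of the limit of $z_i$ we have
\begin{equation}\label{monomial}
 \ee(w'_j(z_i))=(\text{a root of unity})\cdot\prod_m\ee(c_{jm})^{n_{im}} .
\end{equation}
Two points with the same exponents $n_{im}$ differ by an element of $\Gamma$, and so have different images in $B$. In particular the limits of the $z_i$ are distinct. Along the sequence $w'$ is constant on each component of $\zeta$, so this also holds in the limit, and each component embeds in $B$.

Suppose that $z_1,\dots,z_d$ are the limit points over a given point of $B$, and lift them to points with the same $z$-coordinate. Their exponent vectors are distinct. By (\ref{monomial}) the terms in the expansion of a $d\times d$ minor of the matrix $\bigl(\ee(w_j'(z_i))\bigr)$ are distinct monomials in the $\ee(c_{jm})$, with non-zero algebraic coefficients. So every such minor is non-zero.

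On the component at $z_i$ we have $x_j=\ee(w'_j(z_i))\,\ee(u_j^tz)$, where $u_j$ is the $j$-th column of $u$. Hence for any $d$ indices $j$, the sums $\sum x_j\pi^*f_j$ take arbitrary values on these $d$ components. As $d\le\ell$, the limit scheme is spread.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of theorem \ref{thm:main}]
Suppose that $Z$ is a component of $\calB_g(\ell)$ which contains a simple ppav and has codimension less than $g^2/6-4\ell g$. Then $g>24\ell$ and $\dim Z>g^2/3+4\ell g$.

We first note that $Z$ is Hodge generic. By Satake's classification \cite{sa}, an irreducible factor of a special subvariety that acts on a block of rank $2g_i$ has dimension at most $g_i^2/4$, unless it is the standard $\calH_{g_i}$. If the general member is simple and a standard factor occurs, then all irreducible constituents are Galois conjugate to it, so $g_i$ divides $g$. A proper special subvariety with simple general member therefore has dimension at most $g(g+2)/4<\dim Z$.

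Choose $S$ as in section \ref{sec:boundary}, dominating $Z$ and carrying a family $\zeta$ of obstructed smoothable schemes. Let $s$ be the integer nearest to $g/3$, and put $h=g-s$. Then
$$
 (s+2)(g+\ell)-\binom{s+2}2\le\frac{5g^2}{18}+3g+\ell g<\dim Z,
$$
so proposition \ref{prop:boundary} applies. Let $W$ be the closure of $S$ in the relative Hilbert scheme of $\calG$. Let $W_0$ be an irreducible component of its part over $D$ through the point given by the proposition. As the boundary is a Cartier divisor,
$$
 \dim W_0=\dim Z-1 .
$$
All schemes in $W_0$ are obstructed and smoothable, and those in a non-empty open subset are spread. The closure $Z'$ of the image of $W_0$ in $\calA_h$ is Hodge generic. Let $B$ be a very general point of $Z'$ and put $\kappa=\kappa_\ell(B)$. By lemma \ref{lm:kappa},
$$
 \dim Z'\le\binom{h+1}2-\binom{\kappa+1}2+\ell .
$$

We now count the parameters of the spread points of $W_0$ over $B$.
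\begin{enumerate}
\item The scheme $\pi(\zeta)$ depends on at most $\ell g$ parameters. Indeed $G\to B$ is locally trivial, so $\pi(\zeta)$ is the image of a smoothable subscheme of length $\ell$ of $B\times(\CC^*)^s$.
\item Given $\pi(\zeta)$, the point $b$ depends on at most $s(\kappa+\ell)+\ell h=s\kappa+\ell g$ parameters, by proposition \ref{prop:model} and lemma \ref{lm:translates}.
\item Given $b$, the point of $D$ depends on $\binom{s+1}2-1$ parameters.
\item Given this point, $\zeta\subset G$ depends on at most $\ell g$ parameters.
\end{enumerate}
Since $s\kappa-\binom{\kappa+1}2\le\binom s2$ for every integer $\kappa$, adding up gives
$$
 \dim Z\le\binom{h+1}2+s^2+3\ell g+\ell .
$$
Finally,
$$
 \binom{g+1}2-\binom{h+1}2-s^2=\frac{g^2}6-\frac32\left(s-\frac g3\right)^2+\frac s2\ge\frac{g^2}6 .
$$
Thus $\codim Z\ge g^2/6-4\ell g$, a contradiction.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:strata}]
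Let $\ell\le g/25$ be the Milnor number and $k\le\ell$ the expected codimension. Near a point of the stratum, consider the classifying map from $\calA_g$ to the base of the semiuniversal symmetric deformation of the singularities. This base is smooth of dimension $k$, the stratum is the preimage of the origin, and the differential of the map is $\mu_{\Sing\Theta}$. So every component of the stratum has codimension at most $k$.

The scheme $\Sing\Theta$ is contained in the union of the critical schemes of local equations of $\Theta$ at its singular points. This union is a local complete intersection of length $\ell$, and hence is smoothable. Thus the classifying map is a submersion outside $\calB_g(\ell)$. Loci of non-simple ppav have codimension at least $g-1$, so by the theorem
$$
 \codim\calB_g(\ell)\ge\min(g-1,\,g^2/150)>k .
$$
Hence no component of the stratum lies in $\calB_g(\ell)$.
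\end{proof}

\begin{proof}[Proof of corollary \ref{cor:triple}]
(i) Remove the components of $\calB_g(2)$ that contain a simple ppav. The remaining simple ppav lie outside $\calB_g(2)$. Let $z$ be a point of multiplicity at least three on the theta divisor of such a ppav. If $z$ is not an odd two-torsion point, then for $\zeta=\{z,-z\}$ the map $\mu_\zeta$ is zero with one-dimensional target, which is excluded.

So $z=m$ is odd. Let $C$ be the tensor of third derivatives of $\theta_m$ at $0$. For the subscheme of length two at $m$ in a direction $v$, the map $\mu_\zeta$ is $C(v,\cdot,\cdot)$. This quadric is therefore non-zero for all $v\ne0$. By the heat equation, this also says that the $g$ equations of $G_m$ have independent differentials.

(ii) A linear relation among the differentials of the $kg+n$ equations involves a single direction at each odd point. It therefore gives an obstructed smoothable scheme of length at most $2k+n$. The component in question has codimension at most $kg+n<g^2/6-4(2k+n)g$, so it is not contained in $\calB_g(2k+n)$.

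(iii) As $g<g^2/6-16g$, the component is not contained in $\calB_g(4)$, and it is generically smooth by the proof of (i). Suppose that on an open subset the cubic is singular at a point $v$, which we may take to vary holomorphically. Differentiating $C(v,v,v)=0$ and using $C(v,v,\cdot)=0$ shows that the Hessian of $\partial_v^3\theta_m$ at $0$ is conormal to $G_m$. It is thus equal to $C(v',\cdot,\cdot)$ for some $v'$.

The arc $t\mapsto tv-t^3v'/6$ modulo $t^4$ is a symmetric curvilinear subscheme of length four. It lies in $\Sing\Theta$, because $C(v,v,\cdot)=0$ and $\theta_m$ is odd. The coefficient of $t^3$ is the invariant functional $(\partial_v^3-\partial_{v'})/6$, and it kills all second derivatives of $\theta_m$. So the open subset lies in $\calB_g(4)$, a contradiction.
\end{proof}

\end{document}
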